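# Single-fold Diophantine representations from the theory of concatenation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every recursively enumerable set has a single-fold Diophantine representation: a polynomial equation that has exactly one solution for each member of the set, and none for all other numbers. This answers Matiyasevich's single-fold and finite-fold problems. As a consequence, Hilbert's tenth problem remains undecidable for equations with at most one solution in natural numbers, and no computable function bounds that solution. For Lucas sequences, and in particular for the relation $v=F_{2u}$, the unique solution can even be kept polynomially bounded.

The proof passes through the theory of concatenation. We construct a system of word equations with length constraints that has one solution for each term of a geometrically growing sequence, and no others. Evaluating this system in two neighboring numeration bases yields an upper bound on exponents.

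## 1 Introduction

This paper uses word equations to prove a strong form of the negative solution of Hilbert's tenth problem: every recursively enumerable set is defined by a polynomial equation that never has more than one solution.

**Counting solutions.** A *Diophantine representation* of $R\subseteq\mathbb N^k$ is an integer polynomial $D$ such that $\vec x\in R$ if and only if $D(\vec x,\vec y)=0$ for some $\vec y\in\mathbb N^m$. It is *finite-fold* if every $\vec x$ has finitely many such $\vec y$, and *single-fold* if every $\vec x$ has at most one.

By Davis, Putnam, Robinson [8] and Matiyasevich [14], every recursively enumerable relation has a Diophantine representation. In 1974, Matiyasevich [15] showed that single-fold representations exist if equations may also use exponentiation. The question whether polynomials suffice goes back to that work. To the best of our knowledge, even its finite-fold version has remained open (see [16]). There are conditional approaches, which build on Davis [7] and assume that a specific quartic equation has only finitely many solutions (see [5, 16]).

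The obstacle is easy to describe. A quadratic equation expresses that a number is *some* term $U_m(a)$ of a Lucas sequence, and a congruence determines $m$ modulo $a-2$. To determine $m$ itself, the classical proofs introduce further terms with prescribed divisibility properties, and there are infinitely many of these. What is missing is a way to certify $m<a-2$ with witnesses that are themselves bounded.

**Concatenation and arithmetic.** Word equations were an early line of attack on Hilbert's tenth problem. In 1968, Matiyasevich [13] used Fibonacci numeration to translate word equations with length constraints into Diophantine equations. Makanin [12] later showed that satisfiability is decidable without length constraints. Gambhir [10] recently showed that it is undecidable with them, by encoding the lengths that arise from repeatedly traversing a cycle of Nielsen transformations.

Our starting point is the logic $\mathsf{FC}$ of Freydenberger and Peterfreund [9], which restricts the theory of concatenation to the factors of one word, and which they propose to extend with length constraints. In $\mathsf{FC}$, no witness is longer than the model. This is the kind of bound that the classical proofs lack. We therefore look for a sentence whose models are sparse, and translate it into arithmetic without changing the number of witnesses.

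**The approach.** Section 3 constructs a system of word equations with length constraints that has exactly one solution for each term of the sequence $1,4,24,149,\dots$. Like [10], it follows a cycle of Nielsen transformations, but we use no result from that paper.

Section 4 translates this system into arithmetic, following the idea of [13] with a variable base $\beta_a\approx a$. This allows us to express that a number is a power of $\beta_a$ whose exponent belongs to the sequence.

Section 5 compares two such powers, in the bases $\beta_a$ and $\beta_{a+1}$. As the sequence is sparse, they can only be close if their exponents are equal. As the bases differ, the common exponent must then be less than $a$. This is the missing certificate.

We obtain single-fold representations for all recursively enumerable relations (Theorem 5.3). For Lucas sequences, we also obtain polynomially bounded solutions (Theorem 5.5). All proofs are in the appendix. The only external results that they use are Tarski's quantifier elimination, the four-square theorem, and Matiyasevich's theorem from [15].

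## 2 Preliminaries

Let $\mathbb N=\{0,1,2,\dots\}$, and let $\varepsilon$ be the empty word. A vector is *positive* if all its entries are. The *height* of an integer tuple is the largest absolute value of an entry. All constants in $O$-notation are absolute.

**Word equations.** A *word equation* $\eta_L\doteq\eta_R$ consists of two words over terminals and variables. A *length constraint* is a linear equation or inequality with integer coefficients over the lengths $|x|$ of variables. A *system* is a finite set of word equations and length constraints. A *solution* over an alphabet $\Sigma$ maps the variables to $\Sigma^*$ such that all of these hold.

**Single-fold definitions.** A *condition* is a Boolean combination of inequalities $P>0$, where each $P$ is an integer polynomial. By Tarski [18], every first-order formula over $(\mathbb R,0,1,+,\times,<)$ is equivalent to a condition.

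A *single-fold definition* of $R\subseteq\mathbb N^k$ is a condition $\varphi(\vec x,\vec y)$ such that, for each $\vec x\in\mathbb N^k$, exactly one $\vec y\in\mathbb Z^m$ satisfies $\varphi$ if $\vec x\in R$, and none does otherwise. We call this $\vec y$ the *witness*.

**Lemma 2.1.** *If $R$ has a single-fold definition, it has a single-fold Diophantine representation. The solution for $\vec x\in R$ is bounded by a polynomial in the heights of $\vec x$ and its witness.*

Single-fold definitions can be composed. If an auxiliary number is determined by earlier ones through a relation with a single-fold definition, we add that number and its witness to the witness. We can also distinguish cases according to a condition, setting the witness entries of the unused case to $0$.

**Lucas sequences.** For $a\ge2$, let $U_0(a)=0$, $U_1(a)=1$, and $U_{n+2}(a)=aU_{n+1}(a)-U_n(a)$. For example, $U_n(2)=n$, and $U_n(3)$ is the Fibonacci number $F_{2n}$.

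For $a\ge3$, let $\beta=\beta_a$ be the larger root of $t^2-at+1$. It is irrational and satisfies $\beta+\beta^{-1}=a$ and $a-1<\beta<a$. We represent $x=i+j\beta\in\mathbb Z[\beta]$ by its integer *coordinates* $i,j$. Its *conjugate* is $\bar x:=i+j\beta^{-1}$.

Conjugation is a ring automorphism, and $x\bar x$ is a nonzero integer if $x\ne0$. Moreover, $x-\bar x=j\delta$ for $\delta:=\beta-\beta^{-1}$. As $\beta_a$ is first-order definable from $a$ over the reals, we may use it in conditions. The following facts are standard.

**Lemma 2.2.** *Let $a\ge3$ and $n\ge0$.*

1. *We have $\beta^n=U_{n+1}(a)-U_n(a)\beta^{-1}$, and $0\le U_n(a)<U_{n+1}(a)$, and $(a-1)^n\le U_{n+1}(a)\le a^n$.*
2. *The $\eta\in\mathbb Z[\beta]$ with $\eta\bar\eta=1$ and $\eta\ge1$ are exactly the $\beta^m$ with $m\in\mathbb N$.*
3. *We have $U_n(a)\equiv U_n(b)\pmod{a-b}$ for $2\le b<a$.*

## 3 A sentence with sparse models

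Throughout this section, $\Sigma$ is any alphabet that contains $\mathtt 0,\mathtt 1,\mathtt 2,\mathtt 3$. We first construct a system whose solutions form a tree. We then combine several copies of it to isolate one branch.

### 3.1 Words with three periods

For $i\in\{1,2,3\}$, let $M_i$ be the $3\times3$ matrix that adds entry $i$ of a vector to the other two entries. Let $\Gamma$ be the monoid that these matrices generate.

**Definition 3.1.** Let $\vec u\in\mathbb N^3$ have entries $u_i\ge2$, and let $s_i$ be the letter $i$ followed by $\mathtt 0^{u_i-1}$. The system $\mathcal A_{\vec u}$ has the variables $w,x_1,x_2,x_3,z_0,z_1,z_2,z_3$ and consists of
$$x_i\,w\doteq w\,s_i\,z_i\quad(i=1,2,3),\qquad w\doteq s_3\,z_0,$$
$$|x_1|+|x_2|+|x_3|=2|w|+u_1+u_2+u_3 .$$
The *length vector* of a solution is $(|x_1|,|x_2|,|x_3|)$.

In other words, $w$ has three periods, and their sum exceeds $2|w|$ by a constant. Castelli, Mignosi, and Restivo [6] connected extremal words of this kind to the words of Arnoux and Rauzy [2]. We use the same descent, with the markers $s_i$ fixing the point where it ends.

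**Lemma 3.2.** *Taking length vectors is a bijection from the solutions of $\mathcal A_{\vec u}$ to $\{MM_3\vec u\mid M\in\Gamma\}$. Every solution maps all variables into $\{s_1,s_2,s_3\}^*$.*

**Example 3.3.** Let $\vec u=(2,2,2)$. The solution for $M_3\vec u=(4,4,2)$ has $w=\mathtt{30}$ and $(x_1,x_2,x_3)=(\mathtt{3010},\mathtt{3020},\mathtt{30})$. The solution for $M_2M_3\vec u=(8,4,6)$ has $w=\mathtt{302030}$ and $(x_1,x_2,x_3)=(\mathtt{30203010},\mathtt{3020},\mathtt{302030})$.

### 3.2 Isolating one branch

Let $\tau\approx1.839$ be the real root of the irreducible polynomial $t^3-t^2-t-1$. We identify $(p,q,r)\in\mathbb Z^3$ with $p+q\tau+r\tau^2$, and write $\vec u*\vec v$ for the product in $\mathbb Z[\tau]$. The matrix $S:=M_1M_2M_3$ acts as
$$S(p,q,r)=(p+q+2r,\;\; p+2q+3r,\;\; p+2q+4r),$$
which is multiplication by $\tau^3$. We use the open cones
$$K:=\{\vec v\in\mathbb R^3\mid 0<v_1<v_2<v_3<v_1+v_2\},$$
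$$H:=\{\vec v\in\mathbb R^3\mid \vec v\text{ is positive and }v_1>v_2+v_3\}.$$

Vectors in $K$ satisfy the strict triangle inequalities, and $\Gamma$ preserves these. Hence, $\Gamma$ never leads from $K$ to $H$. In the language of the Rauzy gasket (see [3]), $H$ is a hole. The next lemma states that finitely many multipliers suffice to move every vector into an image of this hole.

**Lemma 3.4.** *There are $\vec u_1,\dots,\vec u_d\in K\cap\mathbb N^3$, with all entries at least $2$, such that for every positive $\vec v\in\mathbb N^3$, we have $\vec u_j*\vec v\in S^nH$ for some $j$ and some $n\ge0$.*

We fix these vectors for the rest of the paper.

**Definition 3.5.** The system $\mathcal T$ consists of copies of $\mathcal A_{\vec u_1},\dots,\mathcal A_{\vec u_d}$ on disjoint sets of variables, and the following requirements on three new variables $p,q,r$:

- $y\,\mathtt 0\doteq\mathtt 0\,y$ and $|y|\ge1$ for each $y\in\{p,q,r\}$;
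- the length vector of the $j$-th copy is $\vec u_j*(|p|,|q|,|r|)$ for each $j$.

The last requirement is linear, as the $\vec u_j$ are constants. For $k\ge1$, let $N_k$ be the first entry of $S^k(1,0,0)$. This is the sequence $1,4,24,149,\dots$.

**Theorem 3.6.** *The solutions of $\mathcal T$ are $\sigma_1,\sigma_2,\dots$, where $\sigma_k$ is the unique solution with $(|p|,|q|,|r|)=S^k(1,0,0)$. In $\sigma_k$, we have $|p|=N_k$ and $|p|+|q|+2|r|=N_{k+1}$, and every variable is mapped to a word of length $O(N_k)$ from $\{\varepsilon\}\cup\{\mathtt 0,\mathtt 1,\mathtt 2,\mathtt 3\}^*\mathtt 0$. Furthermore, $4N_k\le N_{k+1}\le7N_k$.*

To read this as a statement on $\mathsf{FC}$, equate the universe variable with the concatenation of the left sides of all equations of $\mathcal T$, and quantify the other variables existentially. The result is an existential-positive sentence with length constraints. It has one model for each $k$, and one witness for each model.

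## 4 From words to numbers

Writing words in an integer base would require exponentiation, which is what we want to define. But by Lemma 2.2, a condition can express that a number is *some* power of $\beta_a$. We therefore use $\beta=\beta_a$ as the base, where $a\ge5$ and thus $\beta>4$.

**Definition 4.1.** The *value* of a word $w=d_{n-1}\cdots d_0$ over $\{0,\dots,a-1\}$ is $[w]:=\sum_i d_i\beta^i$, and its *code* is $([w],\beta^{|w|})$. The word is *admissible* if each of its prefixes $p$ satisfies $[p]<\beta^{|p|}$ and $\overline{[p]}<\beta$. Let $\mathcal W_a$ be the set of admissible words that are empty or end in $\mathtt 0$.

If two words have the codes $(x_1,\eta_1)$ and $(x_2,\eta_2)$, their concatenation has the code
$$(x_1\eta_2+x_2,\;\eta_1\eta_2).\tag{1}$$
The next lemma is a version of the known description of quadratic $\beta$-integers through their conjugates (see [4]).

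**Lemma 4.2.** *Taking codes is a bijection from $\mathcal W_a$ to the set of all $(x,\eta)\in\mathbb Z[\beta]^2$ with*
$$\eta\bar\eta=1,\qquad \eta\ge1,\qquad 0\le x<\eta,\qquad 0\le\bar x<1.\tag{2}$$
*Moreover, $\mathcal W_a$ is closed under concatenation and contains $\{\mathtt 0,\mathtt 1,\mathtt 2,\mathtt 3\}^*\mathtt 0$.*

As a word has only one code, the translation preserves the number of solutions.

**Proposition 4.3.** *There is a condition $T(a,\vec c)$ such that, for every integer $a\ge5$, the integer tuples that satisfy it can be listed as $\vec c_1,\vec c_2,\dots$ with the following properties. The height of $\vec c_k$ is at most $a^{O(N_k)}$. Two fixed polynomials in $\beta_a$ and $\vec c$ take the values $\beta_a^{N_k}$ and $\beta_a^{N_{k+1}}$ at $\vec c_k$.*

## 5 Single-fold representations

### 5.1 Bounding the exponent

Let $\Lambda$ be the set of all $(a,n,y,z)\in\mathbb N^4$ with $a\ge3$, $y=U_n(a)$, and $z=U_{n+1}(a)$. By Lemma 2.2, this relation states that $z-y\beta_a^{-1}=\beta_a^n$.

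We begin with the case that $a$ is large compared to $n$. This is where we use $T$ in the two bases $\beta_a$ and $\beta_{a+1}$.

**Lemma 5.1.** *The restriction of $\Lambda$ to $a\ge28(n+1)$ has a single-fold definition with witnesses of height at most $a^{O(n+1)}$.*

From here, the congruence method of Robinson [17] gives us all other parameters.

**Lemma 5.2.** *The relation $c=b^n$ has a single-fold definition. So does $\Lambda$, with witnesses of height at most $(a+n)^{O((n+1)^2)}$.*

### 5.2 Recursively enumerable relations

An *exponential term* is built from variables and natural numbers by addition, multiplication, and exponentiation, where $0^0=1$. We use the following result.

**Matiyasevich's theorem** ([15], see also [11]). *For every recursively enumerable $R\subseteq\mathbb N^k$, there are exponential terms $E_L,E_R$ such that $E_L(\vec x,\vec y)=E_R(\vec x,\vec y)$ has exactly one solution $\vec y\in\mathbb N^m$ if $\vec x\in R$, and none otherwise.*

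Together with Lemma 5.2, this yields our main result.

**Theorem 5.3.** *Every recursively enumerable relation on $\mathbb N$ has a single-fold Diophantine representation.*

As Matiyasevich pointed out in [15], such representations lead to finiteness theorems that cannot be made effective. We now have these for polynomials.

**Corollary 5.4.** *There is an integer polynomial $D(t,\vec y)$ with the following properties.*

1. *For each $t\in\mathbb N$, the equation $D(t,\vec y)=0$ has at most one solution in natural numbers.*
2. *Given $t$, it is undecidable whether it has a solution.*
3. *No total computable function of $t$ bounds the height of the solution.*

*The same holds for solutions in integers (with another polynomial) if "at most one" is replaced by "finitely many".*

### 5.3 Arithmetic over finite models

Adleman and Manders [1] initiated the study of the size of Diophantine witnesses, and showed that polynomially many bits suffice for exponentiation. For Lucas sequences, we obtain a unique witness with linearly many bits. This is inherited from the linear bound on word lengths in Theorem 3.6.

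**Theorem 5.5.** *The relation $y=U_n(a)$ with $a\ge3$ has a single-fold Diophantine representation whose solutions have height at most $(a+y)^{O(1)}$.*

Thus, the relation $v=F_{2u}$ that completed the solution of Hilbert's tenth problem [14] needs no quantifier that leaves a finite universe. Let $\mathfrak N_N$ be the structure on $\{0,\dots,N\}$ with $0$, $1$, the order, and ternary relations for addition and multiplication.

**Corollary 5.6.** *There is an existential first-order formula that defines $v=F_{2u}$ in $\mathfrak N_N$ for all $N\ge1$.*

## 6 Conclusions and future work

Translating word equations into arithmetic was originally meant to transfer undecidability. The translation also preserves the number of solutions and controls their size, and these two properties are what we used. Our only input from the theory of concatenation is a single system with sparse, uniquely determined solutions.

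### Future work

**Explicit polynomials.** Lemma 3.4 uses compactness, and we made no attempt to keep $d$ small. It would be interesting to know how few unknowns a single-fold representation of exponentiation needs.

**Integer bases.** Theorem 5.5 relies on $\beta_a$ being a unit. We do not know whether $c=2^n$ has a representation whose solutions are bounded by a polynomial in $c$.

**Other domains.** Over $\mathbb Z$, our results give finite-fold representations. They would be single-fold if $\mathbb N$ had a single-fold definition by a polynomial equation with integer unknowns.

## A Appendix for Section 2

### A.1 Proof of Lemma 2.1

Replace every integer unknown $y$ by $y^+-y^-$, where $y^+,y^-\in\mathbb N$, and add the equation $y^+y^-=0$. For every atom $P>0$, introduce $e,s\in\mathbb N$ with the equations
$$e(e-1)=0\qquad\text{and}\qquad P=e(s+1)-(1-e)s .$$
These have exactly one solution for each integer value of $P$. It satisfies $s\le|P|$, and $e=1$ holds if and only if $P>0$.

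The truth value of the condition is an integer polynomial in the bits $e$, and we require it to be $1$. Finally, we combine all equations into one by summing squares. ∎

### A.2 Proof of Lemma 2.2

We write $U_n$ for $U_n(a)$. The identity in (1) holds for $n=0$, and $\beta=a-\beta^{-1}$ gives
$$\beta(U_{n+1}-U_n\beta^{-1})=U_{n+2}-U_{n+1}\beta^{-1}.$$
The inequalities also follow by induction, as $0\le U_n<U_{n+1}$ implies $(a-1)U_{n+1}<U_{n+2}\le aU_{n+1}$.

For (2), the powers of $\beta$ have the stated properties. Conversely, after dividing $\eta$ by a power of $\beta$, we may assume $1\le\eta<\beta$. Then $\eta-\bar\eta=\eta-\eta^{-1}$ lies in $[0,\delta)$ and is an integer multiple of $\delta$. Hence, $\eta=1$.

Claim (3) holds because $U_n(a)$ is an integer polynomial in $a$. ∎

## B Appendix for Section 3

If $\vec v$ is positive, then $M_i\vec v$ is positive and has its unique smallest entry at position $i$. As the $M_i$ are invertible, we can cancel equal factors from the left and obtain the following.

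**Observation B.1.** *If $M_{i_1}\cdots M_{i_m}\vec v=M_{j_1}\cdots M_{j_n}\vec v\,'$ for positive $\vec v,\vec v\,'\in\mathbb R^3$, then one of the sequences $i_1\cdots i_m$ and $j_1\cdots j_n$ is a prefix of the other.*

### B.1 Proof of Lemma 3.2

A *configuration* is a tuple of words $(X_1,X_2,X_3,Y_1,Y_2,Y_3,W)$ such that, for each $i$, we have $X_iW=WY_i$ and $Y_i$ starts with the letter $i$. In particular, $|X_i|=|Y_i|\ge1$. Its *length vector* is $(|X_1|,|X_2|,|X_3|)$, and its *excess* is $\sum_i|X_i|-2|W|$.

The solutions of $\mathcal A_{\vec u}$ correspond bijectively to the configurations of excess $u_1+u_2+u_3$ in which each $Y_i$ starts with $s_i$ and $W$ starts with $s_3$.

**Lifting.** The *$i$-lift* of a configuration keeps $X_i$ and $Y_i$, and performs the replacements
$$W\mapsto X_iW=WY_i,\qquad X_j\mapsto X_iX_j,\qquad Y_j\mapsto Y_jY_i\qquad(j\ne i).$$
The result is a configuration, because
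$$X_i\cdot WY_i=X_iW\cdot Y_i\qquad\text{and}\qquad X_iX_j\cdot WY_i=X_iW\cdot Y_jY_i.$$
The lift preserves the excess and multiplies the length vector by $M_i$.

**Descent.** We claim that every configuration with $|W|\ge\min_i|X_i|$ is a lift. Let $X_i$ be shortest. As $X_iW=WY_i$, we can write $W=X_iW'$, and canceling $X_i$ gives $W=W'Y_i$.

Let $j\ne i$. The word $X_jW=WY_j$ starts with $X_i$, and $|X_j|\ge|X_i|$. Hence, $X_j=X_iX_j'$ for some $X_j'$. Canceling $X_i$ gives
$$X_j'W'Y_i=W'Y_j .$$
As $|Y_j|\ge|Y_i|$, we obtain $Y_j=Y_j'Y_i$ and $X_j'W'=W'Y_j'$ for some $Y_j'$. This word is not empty, because $Y_i$ and $Y_j$ start with different letters. Thus, it starts with $j$. The words $X_i,Y_i,W'$ and the $X_j',Y_j'$ form a configuration, and its $i$-lift is the given one.

Each such step decreases $\sum_i|X_i|$. Hence, every configuration is obtained by a sequence of lifts from a *base*, by which we mean a configuration with words $X_i^0,Y_i^0,W^0$ and $|W^0|<\min_i|X_i^0|$. By induction on the number of lifts, $W^0$ is a prefix of $W$, and
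$$Y_i\in Y_i^0\,\{Y_1^0,Y_2^0,Y_3^0\}^* .$$

**The base of a solution.** As $X_i^0W^0=W^0Y_i^0$ and $|W^0|<|Y_i^0|$, we have $Y_i^0=R_iW^0$ with $R_i\ne\varepsilon$. The excess is therefore $|R_1|+|R_2|+|R_3|+|W^0|$.

Now assume that the configuration comes from a solution. Then $W^0$ is empty or starts with $\mathtt 3$. Consequently, the prefix $R_i$ of $Y_i$ is either all of $Y_i$, or followed by one of $\mathtt 1,\mathtt 2,\mathtt 3$. But the letters of $Y_i$ at positions $2,\dots,u_i$ are $\mathtt 0$. Hence, $|R_i|\ge u_i$.

As the excess is $u_1+u_2+u_3$, we conclude that $W^0=\varepsilon$ and $|R_i|=u_i$. Thus, the base is $(s_1,s_2,s_3,s_1,s_2,s_3,\varepsilon)$.

**The bijection.** Consider any sequence of lifts from this base. All resulting words belong to $\{s_1,s_2,s_3\}^*$, and $Y_i\in s_i\{s_1,s_2,s_3\}^*$. If there is no lift, $W$ is empty. If the first lift is an $i$-lift, then $W\in s_i\{s_1,s_2,s_3\}^*$.

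Hence, the solutions are exactly the results of the sequences that start with a $3$-lift, and they map all variables into $\{s_1,s_2,s_3\}^*$. Their length vectors are the $MM_3\vec u$ with $M\in\Gamma$.

Finally, assume that two sequences yield the same length vector. By Observation B.1, canceling leaves an equation $M\vec u=\vec u$, where $M$ is the product of the remaining factors. Every $M_i$ increases the sum of the entries, so there are no remaining factors. Hence, the sequences and the solutions are equal. ∎

### B.2 Proof of Lemma 3.4

Let $\kappa$ be a non-real root of $t^3-t^2-t-1$. The product of the three roots is $1$, so $|\kappa|=\tau^{-1/2}<1$. For $\vec v\in\mathbb R^3$, let $\vec v(t):=v_1+v_2t+v_3t^2$. A real polynomial of degree at most two that vanishes at $\tau$ and $\kappa$ has three roots and is zero. Hence, $\vec v\mapsto(\vec v(\tau),\vec v(\kappa))$ is a linear bijection from $\mathbb R^3$ to $\mathbb R\times\mathbb C$.

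**A coordinate for directions.** On the half-space $P:=\{\vec v\mid\vec v(\tau)>0\}$, which contains all positive vectors, define
$$\rho(\vec v):=\vec v(\kappa)/\vec v(\tau)\in\mathbb C .$$
This map has the following properties.

- It is continuous, open, and surjective. Two vectors have the same image if and only if they are positive multiples of each other. In particular, $\rho(P\cap\mathbb Z^3)$ is dense in $\mathbb C$.
- For $\vec u,\vec v\in P\cap\mathbb Z^3$, we have $\vec u*\vec v\in P$ and $\rho(\vec u*\vec v)=\rho(\vec u)\rho(\vec v)$. Moreover, $\rho(\vec v)\ne0$, as $\kappa$ has degree three.
- We have $SP=P$ and $\rho(S\vec v)=\theta\rho(\vec v)$, where $\theta:=(\kappa/\tau)^3$ satisfies $0<|\theta|<1$.
- If $\vec v$ is positive, then $|\rho(\vec v)|\le1$.

The vector $(\tau^{-1},\tau-1,1)\approx(0.54,0.84,1)$ lies in $K$. Its polynomial is $(t^3-t^2-t-1)/(t-\tau)$, so $\rho$ maps it to $0$. As $K$ is an open cone, it contains every $\vec v\in P$ for which $|\rho(\vec v)|$ is sufficiently small.

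**Choosing the multipliers.** The set $\rho(H)$ is open and not empty. By density, the open sets
$$\{z\in\mathbb C\mid\rho(\vec g)\,z\in\rho(H)\},\qquad\vec g\in P\cap\mathbb Z^3,$$
cover the compact annulus $Z:=\{z\mid|\theta|\le|z|\le1\}$. Choose $\vec g_1,\dots,\vec g_d$ whose sets cover $Z$. Then choose $m\in\mathbb N$ so large that all $\vec u_j:=2S^m\vec g_j$ lie in $K$. The entries of these vectors are positive even integers.

Now let $\vec v\in\mathbb N^3$ be positive. As $0<|\rho(\vec v)|\le1$, we have $\rho(\vec v)=\theta^lz$ for some $l\in\mathbb N$ and $z\in Z$. Choose $j$ with $\rho(\vec g_j)z\in\rho(H)$. The vector
$$\vec h:=S^{-(m+l)}(\vec u_j*\vec v)$$
lies in $P$ and has $\rho(\vec h)=\rho(\vec g_j)z\in\rho(H)$. As $H$ is a cone, $\vec h\in H$. ∎

### B.3 Proof of Theorem 3.6

**Existence and uniqueness.** Let $k\ge1$ and $\vec v=S^k(1,0,0)$. Then $\vec u_j*\vec v=S^k\vec u_j$, and $S^k\in\Gamma M_3$. By Lemma 3.2, the $j$-th copy has exactly one solution with this length vector. The words $p,q,r$ commute with $\mathtt 0$, so they are the powers of $\mathtt 0$ with the prescribed lengths. This yields exactly one solution $\sigma_k$.

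**There are no other solutions.** Consider any solution. The vector $\vec v:=(|p|,|q|,|r|)$ is positive. By Lemma 3.4, there are $j$, $n\ge0$, and $\vec h\in H$ with $\vec u_j*\vec v=S^n\vec h$. By Lemma 3.2, there is also a sequence $i_1\cdots i_m$ with
$$M_{i_1}\cdots M_{i_m}\vec u_j=\vec u_j*\vec v=(M_1M_2M_3)^n\vec h .$$
According to Observation B.1, there are two cases.

First, assume that $(123)^n$ is a prefix of $i_1\cdots i_m$. Then $\vec h\in\Gamma\vec u_j$. Each entry of $\vec u_j\in K$ is smaller than the sum of the other two, and every $M_i$ preserves this property. For example, the three inequalities for $M_1(e,f,g)=(e,e+f,e+g)$ are
$$0<e+f+g,\qquad f<e+g,\qquad g<e+f.$$
This contradicts $\vec h\in H$.

Hence, $i_1\cdots i_m$ is a proper prefix of $(123)^n$. Then $\vec u_j$ is obtained from $\vec h$ by applying the remaining factors. The smallest entry of $\vec u_j$ is the first, so the leftmost remaining factor is $M_1$. Thus, $i_1\cdots i_m=(123)^k$ for some $k\ge0$, and $\vec u_j*\vec v=S^k\vec u_j$.

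As $\mathbb Z[\tau]$ is an integral domain, we can cancel $\vec u_j$ and obtain $\vec v=S^k(1,0,0)$. Since $\vec v$ is positive, $k\ge1$.

**Bounds.** Let $(e,f,g)=S^k(1,0,0)$ with $k\ge1$. The formula for $S$ shows that $e\le f\le g\le2e$. Hence, $N_{k+1}=e+f+2g$ lies between $4N_k$ and $7N_k$.

In each copy, the $|x_i|$ are fixed linear functions of $e,f,g$, and no variable is longer than $|x_1|+|x_2|+|x_3|$. Thus, all lengths are $O(N_k)$. The claim on the form of the words follows from Lemma 3.2, as every $s_i$ ends in $\mathtt 0$. ∎

## C Appendix for Section 4

### C.1 Proof of Lemma 4.2

We first observe that for all $x=i+j\beta\in\mathbb Z[\beta]$,
$$x\ge0\ \text{ and }\ \bar x<\beta\quad\text{imply}\quad\bar x\le x.\tag{3}$$
As $x-\bar x=j\delta$, we need to exclude $j<0$. If $j\le-2$, then $\bar x\ge2\delta>\beta$. If $j=-1$, then $i\ge\beta$, and hence $i\ge a$ and $\bar x\ge a-\beta^{-1}=\beta$.

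**Uniqueness.** Let $w=pd$ be admissible, where $d$ is a digit. Then $\overline{[w]}=d+\overline{[p]}/\beta$ and $0\le\overline{[p]}<\beta$. Thus, $d=\lfloor\overline{[w]}\rfloor$ and $[p]=([w]-d)/\beta$. By induction, an admissible word is determined by its length and its value. We also see that an admissible word $w$ belongs to $\mathcal W_a$ if and only if $\overline{[w]}<1$.

**Existence.** We show by induction on $n$ that every $x\in\mathbb Z[\beta]$ with $0\le x<\beta^n$ and $0\le\bar x<\beta$ is the value of an admissible word of length $n$.

For $n=0$, (3) gives $0\le\bar x\le x<1$. As $\delta>1$, we have $j=0$. Hence, $x$ is an integer, and $x=0$.

For $n\ge1$, let $d:=\lfloor\bar x\rfloor\in\{0,\dots,a-1\}$ and $y:=(x-d)/\beta\in\mathbb Z[\beta]$. By (3), we have $0\le y<\beta^{n-1}$. Moreover, $\bar y=\beta(\bar x-d)\in[0,\beta)$. Hence, $y=[p]$ for an admissible $p$ of length $n-1$, and $pd$ is admissible with value $x$.

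Together with Lemma 2.2(2), this proves the bijection.

**Concatenation.** Let $v,w\in\mathcal W_a$. Then $vw$ is empty or ends in $\mathtt 0$. To see that it is admissible, let $p$ be a prefix of $w$, and let $m:=|p|$.

The number $g:=\beta^{|v|}-[v]$ is positive, and $\bar g=\beta^{-|v|}-\overline{[v]}$ lies in $(-1,1]$. As $|g\bar g|\ge1$, we have $g\ge1$. Therefore,
$$[vp]=\beta^m[v]+[p]<\beta^m([v]+1)\le\beta^{|vp|}.$$

Likewise, $f:=\beta-\overline{[p]}$ is positive, and $\bar f=\beta^{-1}-[p]$ satisfies $|\bar f|<\beta^m$. Hence, $f>\beta^{-m}$, and
$$\overline{[vp]}=\beta^{-m}\,\overline{[v]}+\overline{[p]}<\beta^{-m}+\beta-f<\beta .$$

**Small digits.** Let $p\in\{\mathtt 0,\mathtt 1,\mathtt 2,\mathtt 3\}^m$. As $\beta>4$, we have $[p]\le3(\beta^m-1)/(\beta-1)<\beta^m$ and $\overline{[p]}<3\beta/(\beta-1)<\beta$. Thus, all words over these digits are admissible. ∎

### C.2 Proof of Proposition 4.3

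For each variable $y$ of $\mathcal T$, the tuple $\vec c$ has four entries, the coordinates of a pair $(x_y,\eta_y)\in\mathbb Z[\beta]^2$. The condition $T$ states the following.

- Each pair $(x_y,\eta_y)$ satisfies (2).
- For each word equation, computing the codes of its two sides by (1) gives the same result.
- For each length constraint $e_0+\sum_y e_y|y|=0$ (or $\ge0$), we have $\beta^{e_0}\prod_y\eta_y^{e_y}=1$ (or $\ge1$).

This is one first-order statement on $a$ and $\vec c$ over the reals, and hence a condition.

By Lemma 4.2, the first item means that $\vec c$ describes a substitution with values in $\mathcal W_a$, and each such substitution has exactly one description. Each side of an equation of $\mathcal T$ is a concatenation of variables, words $s_i$, and the word $\mathtt 0$. It is therefore mapped into $\mathcal W_a$, where equal codes mean equal words.

Hence, the tuples that satisfy $T$ correspond bijectively to the solutions of $\mathcal T$ over $\{0,\dots,a-1\}$ with values in $\mathcal W_a$. By Theorem 3.6 and Lemma 4.2, these are exactly the $\sigma_k$. Let $\vec c_k$ describe $\sigma_k$. Then
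$$\eta_p=\beta^{N_k}\qquad\text{and}\qquad\eta_p\eta_q\eta_r^2=\beta^{N_{k+1}}.$$

Finally, the coordinates of $x=i+j\beta$ satisfy $|j|\le|x|+|\bar x|$ and $|i|\le|\bar x|+|j|$. As all words have length $O(N_k)$, the height of $\vec c_k$ is at most $a^{O(N_k)}$. ∎

## D Appendix for Section 5

### D.1 Proof of Lemma 5.1

Let $a\ge28$, $\beta:=\beta_a$, and $\gamma:=\beta_{a+1}$. We have $\beta<\gamma<\beta^2$, and $\gamma-\beta=1+\beta^{-1}-\gamma^{-1}$ lies strictly between $1$ and $5/4$. Together with $a-1<\beta<a$, this gives
$$1+\frac1a<\frac\gamma\beta<1+\frac2a.\tag{4}$$

**The definition.** The witness for $(a,n,y,z)$ consists of an integer $t$ and tuples $\vec c,\vec c\,'$. We require $a\ge28(n+1)$, and $T(a,\vec c)$, and $T(a+1,\vec c\,')$.

By Proposition 4.3, choosing $\vec c$ and $\vec c\,'$ amounts to choosing indices $k,l\ge1$, and the condition can refer to $\beta^{N_k}$, $\beta^{N_{k+1}}$, and $\gamma^{N_{l+1}}$. For $\eta:=z-y\beta^{-1}$, we further require:

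- (a) $\eta\bar\eta=1$ and $\eta\ge1$;
- (b) $\beta^{N_k}\le\beta\eta<\beta^{N_{k+1}}$;
- (c) $\beta^{N_{k+1}}\le\gamma^{N_{l+1}}\le2\beta^{N_{k+1}}$;
- (d) $y=n+t(a-2)$.

**Soundness.** Assume that all requirements hold. We first show that $l=k$. If $l>k$, then
$$\gamma^{N_{l+1}}\ge\beta^{N_{k+1}+1}>2\beta^{N_{k+1}}.$$
If $l<k$, then $N_{k+1}\ge4N_{l+1}$, and
$$\gamma^{N_{l+1}}<\beta^{2N_{l+1}}<\beta^{N_{k+1}}.$$
Both contradict (c). Now (c), (4), and Bernoulli's inequality yield
$$1+\frac{N_{k+1}}a<\Bigl(\frac\gamma\beta\Bigr)^{N_{k+1}}\le2,$$
and thus $N_{k+1}<a$.

By (a) and Lemma 2.2, we have $\eta=\beta^m$ for some $m\in\mathbb N$. As $\beta$ is irrational, $y=U_m(a)$ and $z=U_{m+1}(a)$. By (b), we have $m+1<N_{k+1}\le a-1$, so $m<a-2$. By (d) and Lemma 2.2(3),
$$n\equiv U_m(a)\equiv U_m(2)=m\pmod{a-2}.$$
As $n<a-2$ also holds, we have $m=n$ and $(a,n,y,z)\in\Lambda$.

**Uniqueness.** As $m=n$, (b) states that $N_k\le n+1<N_{k+1}$. This determines $k$, and hence $l$, $\vec c$, and $\vec c\,'$. The integer $t$ is determined by (d).

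**Completeness.** Let $(a,n,y,z)\in\Lambda$ with $a\ge28(n+1)$. As $N_1=1$, there is a $k$ with $N_k\le n+1<N_{k+1}$. Choose this $k$ and $l:=k$. Then (a) and (b) hold, and Lemma 2.2(3) provides the $t$ for (d). Moreover,
$$N_{k+1}\le7N_k\le7(n+1)\le a/4 .$$
By (4), this gives $1<(\gamma/\beta)^{N_{k+1}}<e^{1/2}<2$, which is (c).

As $N_k\le n+1$, the witness has height at most $a^{O(n+1)}$. ∎

### D.2 Proof of Lemma 5.2

Given $b\ge1$ and $n\ge0$, define the auxiliary numbers
$$a_1:=b+28(n+1),\qquad A:=a_1+U_{n+1}(a_1),\qquad Y:=U_n(A),\qquad Z:=U_{n+1}(A).$$
Lemma 5.1 applies to both $(a_1,n)$ and $(A,n)$. Hence, these numbers have a single-fold definition. As $A\le2a_1^{n+1}$, they and their witnesses are bounded by $a_1^{O((n+1)^2)}$. By Lemma 2.2(1),
$$A-b-1>U_{n+1}(a_1)\ge(a_1-1)^n\ge b^n.\tag{5}$$

**Exponentiation.** Let $Q:=b(A-b)-1$. By (5), we have $Q>b^n$. As $b^2-Ab+1=-Q$, there is a ring homomorphism from $\mathbb Z[\beta_A]$ to $\mathbb Z/Q\mathbb Z$ that maps $\beta_A$ to $b$. It maps $\beta_A^{-1}=A-\beta_A$ to $A-b$. Applying it to $\beta_A^n=Z-Y\beta_A^{-1}$ gives
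$$b^n\equiv Z-(A-b)Y\pmod Q.$$
Hence, $c=b^n$ holds if and only if $0\le c<Q$ and $Z-(A-b)Y=c+tQ$ for some integer $t$, which is then unique. We treat $b=0$ as a separate case, in which we require $(n,c)=(0,1)$, or $n>0$ and $c=0$.

**The relation $\Lambda$.** Use the auxiliary numbers for $b:=a\ge3$. By Lemma 2.2 and (5),
$$0\le U_n(a)<U_{n+1}(a)\le a^n<A-a .$$
By Lemma 2.2(3), $U_n(a)$ and $U_{n+1}(a)$ are therefore the remainders of $Y$ and $Z$ modulo $A-a$. We add the two quotients to the witness. They are unique and at most $Z$. ∎

### D.3 Proof of Theorem 5.3

Let $R$ be recursively enumerable, and let $E_L=E_R$ be the equation from Matiyasevich's theorem. We require its unknowns to be nonnegative. Working from the inside out, we replace every subterm $E_1^{E_2}$ by a new unknown $c$, and add the single-fold definition of $c=E_1^{E_2}$ from Lemma 5.2 with fresh witness variables.

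Every assignment to the original variables extends in exactly one way to an assignment that satisfies all added definitions. This extension satisfies the rewritten equation if and only if the original assignment satisfies $E_L=E_R$. Hence, $R$ has a single-fold definition, and Lemma 2.1 completes the proof. ∎

### D.4 Proof of Corollary 5.4

Apply Theorem 5.3 to a set $R\subseteq\mathbb N$ that is recursively enumerable but undecidable. This gives the first two claims. A computable bound would allow us to decide $R$ by a finite search, which gives the third.

For solutions in integers, replace each unknown by a sum of four squares. Every natural number is such a sum in at least one and at most finitely many ways. ∎

### D.5 Proof of Theorem 5.5

We construct a single-fold definition of $\Lambda$ with witnesses of height at most $a^{O(n+1)}$. If $a\ge28(n+1)$, we use Lemma 5.1. Hence, assume $3\le a<28(n+1)$, and let $\beta:=\beta_a$.

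**Changing the base.** There are unique $s\ge1$ and $q,r\in\mathbb N$ with
$$\beta^{s-1}<28(n+1)\le\beta^s,\qquad n=qs+r,\qquad r<s .$$
We add them to the witness, and use Lemma 5.2 to obtain $\beta^s$ and $\beta^r$. This allows us to state the displayed requirements as a condition.

We also add the integer $B:=\beta^s+\beta^{-s}$. It satisfies $\beta_B=\beta^s$ and $B\ge28(q+1)$. Hence, Lemma 5.1 provides $\beta_B^{\,q}$. Finally, we require
$$z-y\beta^{-1}=\beta_B^{\,q}\,\beta^r .$$
The right side is $\beta^n$, so this defines $\Lambda$ in the present case. Every part of the witness is uniquely determined.

**Heights.** As $\beta>2$, we have $s=O(\log(n+2))$. As $a<28(n+1)$, the two uses of Lemma 5.2 need witnesses of height at most
$$(a+s)^{O(s^2)}\le2^{O(\log^3(n+2))}\le2^{O(n+1)}.$$
As $B\le a^s$, the use of Lemma 5.1 needs witnesses of height at most
$$B^{O(q+1)}\le a^{O(n+s)}\le a^{O(n+1)}.$$

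To represent $y=U_n(a)$, we move $z=U_{n+1}(a)\le a^n$ into the witness. Lemma 2.2(1) and $(a-1)^2\ge a$ give $a^{n+1}\le a^2(y+1)^2$. Thus, $n$ and the height of the witness are at most $(a+y)^{O(1)}$. Lemma 2.1 completes the proof. ∎

### D.6 Proof of Corollary 5.6

Apply Theorem 5.5 with $a=3$, and write the equation as $P=Q$, where $P$ and $Q$ have nonnegative coefficients. There is a constant $C$ such that, if $v=F_{2u}\le N$, all numbers that occur when evaluating $P$ and $Q$ at the solution are less than $(N+2)^C$.

The formula guesses an element $d\ge2$ for which $d\cdot d$ exists in $\mathfrak N_N$. It then guesses $4C$ digits in base $d$ for each of these numbers. It links $u$ and $v$ to their digits by Horner's rule, and verifies $P=Q$ by schoolbook addition and multiplication with guessed carries. This takes a fixed number of digit operations, each of which involves only numbers below $d^2$.

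Every successful guess describes a solution of $P=Q$ in $\mathbb N$, so the formula is sound. For $N\ge4$, the choice $d=\lfloor\sqrt N\rfloor$ has $d^4\ge N+2$, so the formula is complete. To cover $N\le3$, we add the pairs $(0,0)$, $(1,1)$, and $(2,3)$ by a disjunction. ∎
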